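# The algebraic Kirchberg–Phillips problem and the Cartan determinant conjecture in characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic 2, the integer $\det(I-N_E)$, where $N_E$ is the adjacency matrix of a finite graph $E$, is a Morita invariant of purely infinite simple Leavitt path algebras. Hence $L_2$ is not isomorphic to its Cuntz splice $L_{2-}$, and the algebraic Kirchberg–Phillips question has a negative answer. This completes the classification of these algebras in characteristic 2. The proof also establishes the Cartan determinant conjecture over algebraically closed fields of characteristic 2.

## 1. Background and results

Preusser [Pr] computes the monoids $V$ and $V^{\rm gr}$ of Leavitt path algebras of hypergraphs. The central question about these invariants, already for ordinary graphs, is whether they classify the algebras.

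Bilich and Dor-On [BD] recently disproved the graded classification conjecture. The older, ungraded problem is the *algebraic Kirchberg–Phillips question* [AALP, CH]: does $(K_0,[1])$ classify purely infinite simple Leavitt path algebras of finite graphs? Its standard test case is the pair $L_2$, $L_{2-}$, with adjacency matrices
$$(2)\qquad\text{and}\qquad\begin{pmatrix}2&1&0\\1&1&1\\0&1&1\end{pmatrix}.$$
Both algebras have $K_0=0$, while $\det(I-N_E)$ is $-1$ and $+1$ respectively. The best previous results are the following.

- The corresponding $C^*$-algebras are isomorphic (Rørdam [Rø]).
- Agreement of $(K_0,[1],\det(I-N_E))$ implies isomorphism, and agreement of $(K_0,\det(I-N_E))$ implies Morita equivalence (Abrams–Louly–Pardo–Smith [ALPS]).
- $K_0$ classifies these algebras up to homotopy (Cortiñas–Montero [CM]).
- Over $\mathbb Z$ there is no *involution-preserving* isomorphism $L_2\cong L_{2-}$ (Johansen–Sørensen [JS]).

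We assume no compatibility with an involution, a grading or a diagonal.

**Theorem A.** *Let $K$ be a field of characteristic 2. Let $E,F$ be finite graphs without sinks in which every cycle has an exit. If $L_K(E)$ and $L_K(F)$ are Morita equivalent $K$-algebras, then $\det(I-N_E)=\det(I-N_F)$.*

**Corollary B.** *Over a field of characteristic 2, purely infinite simple Leavitt path algebras of finite graphs are classified as rings*

- *up to Morita equivalence by $(K_0,\det(I-N_E))$;*
- *up to isomorphism by $(K_0,[1],\det(I-N_E))$.*

*In particular, $L_2$ and $L_{2-}$ are not Morita equivalent over such a field, nor over $\mathbb Z$.*

From now on $k$ is an algebraically closed field, and dg categories are pretriangulated and idempotent complete. A **based category** is a smooth proper dg category $\mathcal C$ over $k$ with objects $X_1,\dots,X_n$ such that

- their Chern characters form a basis of $HH_*(\mathcal C)$;
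- the Euler matrix $(\chi(X_i,X_j))$ is invertible over $\mathbb Z$.

Write $\det\mathcal C=\pm1$ for the determinant of this matrix. The proof of Theorem A has two independent halves.

**Theorem C.** *Let $k$ have any characteristic and let $E,F$ be as in Theorem A. If $L_k(E)$ and $L_k(F)$ are Morita equivalent $k$-algebras, there is a based category $\mathcal D$ with*
$$\det(I-N_E)=\det\mathcal D\cdot\det(I-N_F).$$

**Theorem D.** *If $\operatorname{char}k=2$, every based category has determinant $1$.*

**Corollary E.** *If $\operatorname{char}k=2$, every finite-dimensional $k$-algebra of finite global dimension has Cartan determinant $1$.*

Eilenberg [Ei] showed that this determinant is $\pm1$. The Cartan determinant conjecture asserts that it is $+1$. It was known for special classes, including algebras of global dimension two [Za], positively graded algebras [Wi], quasi-hereditary algebras [BF] and representation-finite algebras [En]. We do not settle either problem in characteristic different from 2.

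*Deduction of A, B and E.* Theorem A follows from C and D by extending scalars.

In Corollary B the graphs satisfy the hypotheses of Theorem A, and the algebras have centre $K$. They are defined over the prime field, so a Morita equivalence of rings becomes $K$-linear after twisting by an automorphism of $K$. This gives necessity of the invariants, and sufficiency is [ALPS]. An equivalence over $\mathbb Z$ would reduce modulo 2.

An algebra as in Corollary E is smooth, and the classes of its indecomposable projectives form a basis of its Hochschild homology [Ke, §2.5]. Their Euler matrix is the Cartan matrix, so Theorem D applies. ∎

Sections 2–3 prove Theorem C, and Sections 4–6 prove Theorem D.

## 2. From Leavitt path algebras to path algebras

Suppose a vertex $v$ emits exactly one edge $e$. Then $r(e)\ne v$. Delete $v$ and $e$, and redirect the edges entering $v$ to $r(e)$. This replaces $L_k(E)$ by its full corner at $1-v$. It preserves our hypotheses and, by a Schur complement, $\det(I-N_E)$. **We may therefore assume that every vertex of $E$ and $F$ emits at least two edges.**

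Let $A=kE$ be the path algebra, $I$ its arrow ideal, and $L=L_k(E)$. Modules are right modules unless stated otherwise. We have $1=\sum_{|\mu|=n}\mu\mu^*$, and $L$ is the increasing union of the $A$-bimodules
$$L^{(n)}=\{z:zI^n\subseteq A\}=\bigoplus_{|\mu|=n}A\mu^*.$$
These are finitely generated projective on the left, so $L$ is a flat left $A$-module.

If $Y$ is an $A$-submodule of an $L$-module $X$, then $Y\otimes_AL\to X$ is injective. Indeed, an element of the kernel is killed by all long paths $\mu$, hence by $\sum\mu\mu^*=1$.

For a division $k$-algebra $D$, put $A_D=D\otimes A$ and $L_D=D\otimes L$. The first lemma adapts standard arguments; compare [AB].

**Lemma 2.1.**

1. *Every submodule of $A_D^r$ is a direct sum of modules $vA_D$. The analogue holds on the left.*
2. *A finitely presented $L_D$-module of finite length is an increasing union of $A_D$-submodules of finite $D$-dimension.*

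*Proof.* (1) Order the monomials of $A_D^r$ by length and then lexicographically. The leading monomials of a submodule $W$ are closed under extension of paths. For each prefix-minimal one, ending at $v$ say, choose $w=wv\in W$ with that leading monomial. Comparing leading monomials gives $W=\bigoplus wA_D$ and $wA_D\cong vA_D$.

(2) Multiplying the relations by long paths, write the module as $Y_1\otimes_AL$, where $Y_1=A_D^r/W$ and $W$ is finitely generated. There are then finitely many elements $w$ in (1), and the non-leading monomials form a basis of $Y_1$.

Suppose this basis is infinite. Some basis monomial is longer than every $w$, so it generates a copy of some $vA_D$. By flatness $Y_1\otimes_AL$ contains $vL_D$. This has infinite length, because $v$ is a sum of at least $2^n$ nonzero orthogonal idempotents for every $n$. Hence $Y_1$ is finite-dimensional, and the images of the $Y_1\otimes_AL^{(n)}$ are as required. ∎

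Choose $D$ containing the group algebra of the free group on symbols $t_e$, $e\in E^1$ (Malcev–Neumann). Let $X$ be the right $D$-space of locally constant $D$-valued functions on the infinite paths of $E$. It is an $L_D$-module: vertices act by restriction, and
$$(fe)(\omega)=t_ef(e\omega),\qquad (fe^*)(e\omega)=t_e^{-1}f(\omega),$$
with value zero elsewhere.

Let $X_0$ consist of the functions depending only on the initial vertex. It is a finite-dimensional $A_D$-submodule, and every $f\in X$ satisfies $fI^n\subseteq X_0$ for large $n$. Thus each $L_D$-submodule of $X$ is generated by its intersection with $X_0$. It follows that $X=X_0\otimes_AL$ is finitely presented and has finite length.

**Lemma 2.2.** *If $z\in L$ and $X_0z\subseteq X_0$, then $z\in A$.*

*Proof.* Induct on $n$ with $z\in L^{(n)}$. For $n>0$, induction gives $a_e:=ze\in Ar(e)$, and $z=\sum a_ee^*$.

Let $a\mapsto\bar a$ be the linear map sending a path $e_1\cdots e_j$ to $t_{e_j}\cdots t_{e_1}$. It is injective on each $Av$. Applying $z$ to the constant function $1$ gives the value $t_e^{-1}\bar a_e$ on paths beginning with $e$. Hence
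$$t_e^{-1}\bar a_e=t_{e'}^{-1}\bar a_{e'}\qquad\text{whenever }s(e)=s(e').$$
Take $e'\neq e$ and compare reduced words. Every word in $\bar a_e$ must begin with $t_e$, so $a_e=b_ee$ with $b_e\in As(e)$. The same equation shows that $b_e$ depends only on $s(e)$. Therefore $z=\sum_vb_v\in A$. ∎

Now put $B=kF$. Write $L_A,L_B$ for the two Leavitt path algebras and $I_A,I_B$ for the arrow ideals. Let ${}_{L_B}U_{L_A}$ and ${}_{L_A}U'_{L_B}$ implement the Morita equivalence, with the pairings written as products.

**Proposition 2.3.** *There are sub-bimodules ${}_BP_A\subseteq U$ and ${}_AQ_B\subseteq U'$, finitely generated projective on each side, such that $PL_A=U$, $QL_B=U'$ and, for some $n$,*
$$I_B^n\subseteq PQ\subseteq I_B,\qquad I_A^n\subseteq QP\subseteq I_A .$$

*Proof.* Write $1=\sum_{i=1}^r u_iu_i'$ in $L_B$. The $D\otimes L_B$-module $Y=X\otimes_{L_A}U'$ is finitely presented of finite length. By Lemma 2.1 it has a finite-dimensional $B_D$-submodule $Y_0$ containing every $X_0\otimes u_i'$. Identify $Y\otimes_{L_B}U$ with $X$ and set
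$$P=\{u\in U:Y_0u\subseteq X_0\}.$$
This is a $B$–$A$-bimodule. Each $u\in U$ satisfies $uI_A^n\subseteq P$ for large $n$, so $PL_A=U$.

If $p\in P$, then $X_0u_i'p\subseteq X_0$, so $u_i'p\in A$ by Lemma 2.2. Thus $P$ embeds in $A^r$, and for large $n$
$$\textstyle\sum u_iI_A^n\subseteq P\subseteq\sum u_iA.$$
So $P$ is finitely generated projective over $A$. Construct $Q$ symmetrically.

The product $PQ$ is a finitely generated right $B$-submodule of $L_B$. Replacing $Q$ by $QI_B^n$, we get $PQ\subseteq I_B$. Replacing $P$ by $PI_A^n$, we also get $QP\subseteq I_A$. Since $PQL_B=UU'=L_B$, we have $1=\sum j_iz_i$ with $j_i\in PQ$ and $z_i\in L_B$. Hence $PQ$ contains a power of $I_B$. The same argument applies to $QP$.

Finally, right multiplication by generators of $Q$ embeds $P$ in a free left $B$-module of finite rank. So $P$ is a direct sum of modules $Bv$. The sum is finite because $I_BP\supseteq PQP\supseteq PI_A^n$ has finite codimension in $P$. The argument for $Q$ is symmetric. ∎

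## 3. Proof of Theorem C

Put $J=PQ$, $\Lambda=B/J$, $P^*=\operatorname{Hom}_A(P,A)$ and $A'=\operatorname{End}_A(P)=P\otimes_AP^*$. Since $PL_A=U$, we have inclusions $B\subseteq A'$ and $Q\subseteq P^*$. Projectivity gives $P\otimes_AQ=J$, and symmetrically $Q\otimes_BP=QP$.

Thus $W_0=P^*/Q$ is an $A$–$\Lambda$-bimodule, finitely presented over $A$, and $P\otimes_AW_0=A'/J$.

There is a finite-dimensional quasi-hereditary algebra $\Gamma$ with an idempotent $\varepsilon$ such that $\varepsilon\Gamma\varepsilon=\Lambda$ [DR]. It has finite global dimension and Cartan determinant $1$ [BF]. Set
$$W=W_0\otimes_\Lambda\varepsilon\Gamma,\qquad T=\begin{pmatrix}A&W\\0&\Gamma\end{pmatrix},\qquad e=\begin{pmatrix}1&0\\0&0\end{pmatrix}.$$
The module $W$ is finitely presented, hence perfect, over $A$. As $\Gamma$ is smooth, $W$ is a perfect bimodule. A triangular dg algebra is smooth exactly when its diagonal entries are smooth and its bimodule is perfect [LS]. So $T$ is smooth, and $\operatorname{Perf}T$ has a semiorthogonal decomposition with components $\operatorname{Perf}A$ and $\operatorname{Perf}\Gamma$.

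**A second decomposition.** The element $1\in A'/J=P\otimes_AW\varepsilon$ commutes with $B$. It therefore defines a complex of $B$–$T$-bimodules in degrees $-1,0$:
$$Y=[\,\varepsilon T\longrightarrow P\otimes_AeT\,].$$
Its endomorphism complex over $T$ is $A'\oplus\Lambda\to A'/J$, which is surjective with kernel $B$. Hence $-\otimes^{\mathbf L}_BY$ embeds $\operatorname{Perf}B$ fully faithfully in $\operatorname{Perf}T$.

As a left $B$-complex, $Y$ is built from $\varepsilon\Gamma$, $P$ and $P\otimes_AW$, so it is perfect. The embedding therefore has a left adjoint. We obtain a second semiorthogonal decomposition, with components $\operatorname{Perf}B$ and
$$\mathcal D\simeq\operatorname{Perf}T/\operatorname{Perf}B.$$
In particular, $\mathcal D$ is smooth and $K_0(\mathcal D)$ is free of finite rank.

**Properness.** The image of $T$ generates $\mathcal D$. Its endomorphism complex is the cone of
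$$Y^*\otimes_B^{\mathbf L}Y\to T,\qquad Y^*=\operatorname{RHom}_T(Y,T).$$
Both $(1-e)Y^*=\Gamma\varepsilon[-1]$ and $(1-e)T$ are finite-dimensional, and $Y$ is perfect over $B$. So the row $1-e$ of the cone has finite-dimensional total cohomology.

For the other row, $eY^*=[P^*\to W_0]\simeq Q$. This row of the cone is built from $Q\otimes_B\varepsilon\Gamma$ and $(A/QP)\otimes^{\mathbf L}_AeT$. Both have finite-dimensional total cohomology, since $eT=A\oplus W$ is perfect over $A$. Thus $\mathcal D$ is proper.

**The determinant.** Let $\mathcal N$ be a smooth category with $K_0(\mathcal N)$ free of finite rank. By smoothness, its finite-dimensional modules form a subcategory
$$\mathcal N^f=\operatorname{Fun}(\mathcal N^{\rm op},\operatorname{Perf}k)\subseteq\mathcal N.$$
Each $y\in\mathcal N^f$ has a dimension vector $\chi(-,y)\in K_0(\mathcal N)^*$. For $x,y\in\mathcal N^f$, the number $\chi(x,y)$ depends only on the two dimension vectors. For $x$ this follows from $\operatorname{RHom}(x,y)^*\simeq\operatorname{RHom}(y\otimes\Theta,x)$, where $\Theta$ is the perfect inverse dualizing bimodule.

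When every element of $K_0(\mathcal N)^*$ is a dimension vector, let $d(\mathcal N)$ be the determinant of the resulting form on $K_0(\mathcal N)^*$. We use three facts.

- A semiorthogonal decomposition of $\mathcal N$ induces one of $\mathcal N^f$, compatibly with the splitting of $K_0(\mathcal N)^*$. So $d$ is defined for $\mathcal N$ exactly when it is defined for both components. It is then multiplicative, since the form is block triangular.
- The vertex simples give $d(\operatorname{Perf}A)=\det(I-N_E)$, and similarly for $B$.
- If $\mathcal N$ is proper, $d(\mathcal N)$ is defined exactly when the Euler form on $K_0(\mathcal N)$ is unimodular, and it is then its determinant.

Comparing the two decompositions of $\operatorname{Perf}T$ shows that the Euler form of $\mathcal D$ is unimodular and that
$$\det(I-N_E)=d(\mathcal D)\det(I-N_F).$$

**Hochschild homology.** Choose objects $X_i$ representing a basis of $K_0(\mathcal D)$. Their Chern characters are linearly independent, because the Euler matrix is invertible. By additivity,
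$$HH_*(\mathcal D)=\operatorname{coker}\big(HH_*(B)\to HH_*(A)\oplus HH_*(\Gamma)\big).$$
The first component of this map is the map $P_*$ induced by $P$, and $P_*Q_*=1-(A/QP)_*$.

The bimodule $A/QP$ is filtered by one-dimensional bimodules, whose functors factor through $\operatorname{Perf}k$. So the image of $(A/QP)_*$ lies in the span of Chern characters. Chern characters also span $HH_*(\Gamma)$ [Ke]. Hence they span $HH_*(\mathcal D)$, and $\mathcal D$ is based. ∎

## 4. The Hopf map and the torus

From now on $\operatorname{char}k=2$. We will detect the sign of a determinant by the Hopf element $\eta\in\pi_1\mathbb S$, which is the class of a transposition. It vanishes in $k$, but survives in a ring built from $k$ and the torus.

For a space $Y$, let $Y\otimes k$ be the colimit of the constant $Y$-diagram in $E_\infty$-ring spectra. Thus $S^1\otimes k=THH(k)$. Bökstedt's theorem says that $\pi_*THH(k)=k[\mu]$ with $|\mu|=2$; see [KN].

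Let $\mathbb T=\mathbb R^2/\mathbb Z^2$ and $R=\mathbb T\otimes k$. The group $\mathbb T\rtimes SL_2(\mathbb Z)$ acts on $R$. Such rings and their homotopy fixed points were studied by Veen [Ve]. Let $\Delta_m\subset\mathbb T$ be the $m$-torsion subgroup.

**Proposition 4.1.** *For some power $m$ of 2, there are an $\mathbb F_2[SL_2(\mathbb F_2)]$-module $M$ and an $SL_2(\mathbb Z)$-equivariant homomorphism $\pi_1R^{h\Delta_m}\to M$ that does not kill $\eta$.*

*Proof.* **Step 1: homotopy groups.** Put $R_0=(S^1\vee S^1)\otimes k$, so that $\pi_*R_0=k[\mu_1,\mu_2]$. The ring
$$k\otimes_{R_0}R=S^2\otimes k=k\otimes_{THH(k)}k$$
has one copy of $k$ in each of degrees 0 and 3, and nothing else. So the cofibre of $R_0\to R$ is $\Sigma^3R_0$. The attaching class in $\pi_2R_0$ is zero, because the two projections $\mathbb T\to S^1$ detect $\pi_2R_0$. Hence
$$\pi_*R=k[\mu_1,\mu_2]\{1,\nu\},\qquad|\nu|=3.$$
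The calculation also holds over $\mathbb F_2$, and we choose generators coming from there. Then $SL_2(\mathbb Z)$ fixes $\nu$. The pinch map sends $\mu$ to $\mu_1+\mu_2$, so a circle map of degree $d$ multiplies $\mu$ by $d$. Therefore $SL_2(\mathbb Z)$ acts on $\pi_*R$ through $SL_2(\mathbb F_2)$.

**Step 2: the module.** Let $M=\pi_1(\tau_{\le5}R)^{h\mathbb T}$. In the homotopy fixed point spectral sequence, the possible contributions are $H^2(B\mathbb T;\pi_3R)$ and $H^4(B\mathbb T;\pi_5R)$. We have $d_2=t_1B_1+t_2B_2$, where the $t_i$ generate $H^2(B\mathbb T)$ and the $B_i$ are the derivations given by the two circle actions.

Here $B_i\mu_i=0$, since $\pi_3THH(k)=0$. The element $B_2\mu_1$ maps to the nonzero class $d\mu$ in $HH_*(THH(k)/k)=HH_*(k[\mu]/k)$. So $B_2\mu_1=\nu$, and symmetrically $B_1\mu_2=\nu$.

Thus $d_2$ kills $H^2(B\mathbb T;\pi_3R)$, and
$$M=H^4(B\mathbb T;\pi_5R)/\operatorname{im}d_2.$$
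This is an $\mathbb F_2[SL_2(\mathbb F_2)]$-module. It is obtained by extension of scalars from its analogue over $\mathbb F_2$.

**Step 3: $\eta\neq0$ in $M$.** In this step we may replace $k$ by $\mathbb F_2$. The algebra $\mathbb F_2\otimes_{\mathbb S}\mathbb F_2$ is the free $E_2$-algebra over $\mathbb F_2$ on a class of degree one [KN, §1]. The factorization homology of free algebras [AF, §5] gives a $\mathbb T$-equivariant splitting
$$\mathbb F_2\otimes_{\mathbb S}R\simeq\bigoplus_{j\geq0}\Sigma^jC_*(\operatorname{Conf}_j;\mathbb F_2),$$
where $\operatorname{Conf}_j$ is the space of $j$-element subsets of $\mathbb T$.

Suppose $\eta=0$ in $M$. Over the 4-skeleton of $B\mathbb T$, the unit $\mathbb S\to R$ then extends fibrewise to the cone $C\eta$. The top cell gives a degree-two section $y$ of $\mathbb F_2\otimes_{\mathbb S} R$ over that skeleton. Since $Sq^2\neq0$ on $C\eta$, the augmentation $R\to\mathbb F_2$ sends $y$ to a nonzero class on each fibre.

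On the summand $j=1$ the augmentation factors through $\Sigma C_*(\mathrm{pt})$, so it vanishes in degree two. The summands $j=0$ and $j\geq3$ have no degree-two classes. Hence the component $j=2$ of $y$ represents the generator of $H_0(\operatorname{Conf}_2)$.

This component extends over all of $B\mathbb T$: the remaining cells have dimension at least 6, and $\operatorname{Conf}_2$ is a 4-manifold. So $C_*(\operatorname{Conf}_2)\to\mathbb F_2$ has an equivariant section. Consequently
$$H^*(B\Delta_2;\mathbb F_2)\to H^*_{\Delta_2}(\operatorname{Conf}_2;\mathbb F_2)$$
is injective. But $\Delta_2=(\mathbb Z/2)^2$ fixes no two-element subset of $\mathbb T$. By the localization theorem [Qu, §4], the map kills a power of the product of the nonzero degree-one classes. This is a contradiction.

**Step 4: finite subgroups.** As $m$ runs through powers of 2, the tower $H^s(B\Delta_m;k)$ is pro-isomorphic to $H^s(B\mathbb T;k)$. Indeed, restriction from $\mathbb Z/2m$ to $\mathbb Z/m$ is zero in odd degrees and bijective in even degrees.

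By induction along the finite Postnikov tower, the groups $M_m=\pi_1(\tau_{\le5}R)^{h\Delta_m}$ form a tower pro-isomorphic to $M$. Choose $m_0$ with $M\to M_{m_0}$ injective, and then $m$ such that $M_m\to M_{m_0}$ lands in its image. The composite $\pi_1R^{h\Delta_m}\to M_m\to M$ is as required. ∎

## 5. Secondary traces

In this section $R$ may be any $E_\infty$-ring, and $\mathcal C$ is a smooth proper $R$-linear stable ∞-category. We need a linear, coherent form of the secondary trace formula of Ben-Zvi and Nadler [BN]. The constructions are suggested by framed field theory on a torus [BN, AFH], but we give them directly and do not use the cobordism hypothesis.

Write $[x,y]$ for the $R$-module of maps. The category $\mathcal E=\operatorname{Fun}_R(\mathcal C,\mathcal C)$ is $\mathcal C^{\rm op}\otimes\mathcal C$. It is generated by the *rank-one* functors
$$G=[d,-]\otimes c,\qquad\text{with left adjoint}\quad G^L=[-,c]^*\otimes d.$$

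The coend $\int^xN(x,x)$ is the Hochschild homology of a category with coefficients in a bimodule $N$. We use its standard properties: functoriality, Morita invariance, invariance under passage to opposites, Fubini, Künneth, and the co-Yoneda lemma. Trace identifies $\int^{V\in\operatorname{Perf}R}[V,V]$ with $R$.

Formulas on elements below denote maps of bimodules built from composition and adjunction. All constructions and homotopies are natural under equivalences of the pair $(R,\mathcal C)$. They are therefore equivariant when a group acts on that pair.

For $G\in\mathcal E$, put
$$H(G)=\int^x[x,Gx].$$
This module is perfect, since it equals $[d,c]$ for rank-one $G$. A transformation $\alpha:FG\to G'F$ induces
$$\rho(F,\alpha):H(G)\to H(G'),\qquad(x,\xi)\mapsto(Fx,\ \alpha_x\circ F\xi).$$
This defines a map $\rho:\int^F[FG,G'F]\to[H(G),H(G')]$. Taking traces gives
$$\lambda:\mathcal H:=\int^{F,G}[FG,GF]\longrightarrow R,\qquad\lambda(F,G,\alpha)=\operatorname{tr}\rho(F,\alpha).$$

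For $G=[d,-]\otimes c$ and $G'=[d',-]\otimes c'$, the Yoneda lemma gives
$$[FG,G'F]=[Fc,c']\otimes[d',Fd],\qquad\rho(F,\beta\otimes\gamma)(f)=\beta\circ Ff\circ\gamma.\tag{1}$$

An element $z\in[\mathrm{id},\mathrm{id}]$ acts on $H(G)$ by $(x,\xi)\mapsto(x,\xi z_x)$.

**Lemma 5.1.** *The map $z\mapsto\operatorname{tr}(z\circ\rho(-))$ is an equivalence $[\mathrm{id},\mathrm{id}]\simeq[\mathcal H,R]$.*

*Proof.* Compute the coend of (1) on the generators $F=[b,-]\otimes a$. Then $\rho$ becomes the co-Yoneda equivalence
$$\int^{a,b}[b,c]^*\otimes[b,d]\otimes[d',a]\otimes[a,c']\simeq[d,c]^*\otimes[d',c'].$$
Thus $\mathcal H\simeq\int^GH(G)^*\otimes H(G)$, whose dual is the module of endomorphisms of the functor $H$. On $\mathcal C^{\rm op}\otimes\mathcal C$ this functor is $[-,-]$, and its endomorphisms are $[\mathrm{id},\mathrm{id}]$. ∎

Taking mates, $[FG,GF]\simeq[G^LF,FG^L]$, defines a *quarter turn*
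$$s:\mathcal H\to\mathcal H,\qquad(F,G,\alpha)\mapsto(G^L,F,\alpha^\flat).$$

**Lemma 5.2.** *There is a homotopy $\sigma:\lambda\simeq\lambda s$.*

*Proof.* By (1), $\mathcal H=\int^{F,c,d}[Fc,c]\otimes[d,Fd]$. The functional $\lambda$ sends $\beta\otimes\gamma$ to the trace of $f\mapsto\beta\circ Ff\circ\gamma$ on $[d,c]$.

The formula for $G^L$ shows that $\rho(G^L,\alpha^\flat)$ sends $(x,\xi)\in H(F)$ to
$$\operatorname{tr}\big(f\mapsto\beta\circ Ff\circ\xi\ \text{ on }[x,c]\big)\cdot(d,\gamma).$$
After taking the coends in $c$ and $d$, this is a pairing $(\int^c[Fc,c])\otimes H(F)\to R$ tensored with the identity of $H(F)$. The trace of a rank-one operator is its functional evaluated on its vector. So $\lambda s$ is obtained by substituting $(d,\gamma)$ for $(x,\xi)$, which gives $\lambda$ by Fubini. ∎

Next, pair $(y,\zeta)\in H(G^L)$ with $(x,\xi)\in H(G)$ by taking the trace of
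$$[y,x]\xrightarrow{\ \xi\ }[y,Gx]\simeq[G^Ly,x]\xrightarrow{\ \zeta\ }[y,x].\tag{2}$$

**Lemma 5.3.** *This pairing is perfect and induces a homotopy $\theta:\lambda\simeq\lambda s^2$.*

*Proof.* For rank-one $G$ it is evaluation $[d,c]^*\otimes[d,c]\to R$, so it is perfect for every $G$.

We have $s^2(F,G,\alpha)=(F^L,G^L,\alpha^L)$. The adjunction $[F^Ly,x]\simeq[y,Fx]$ identifies the endomorphisms in (2) that compute $\langle\rho(F^L,\alpha^L)-,-\rangle$ and $\langle-,\rho(F,\alpha)-\rangle$. It does so naturally in all variables. The two operators are thus transposes, and $\theta$ is the identification of their traces. ∎

Finally, consider
$$\mathcal K=\int^{F,G,J}[FG,J]\otimes[J,GF],$$
with elements $(F,G,J,\phi,\psi)$. Composition along $J$, $F$ or $G$ gives three maps to $\mathcal H$:
$$\begin{aligned}p_0&=(F,G,\ FG\to J\to GF),\\ p_1&=(J,G,\ JG\to GFG\to GJ),\\ p_2&=(F,J,\ FJ\to FGF\to JF).\end{aligned}$$
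By co-Yoneda, $p_0$ is an equivalence. Define $r:\mathcal K\to\mathcal K$ by
$$r(F,G,J,\phi,\psi)=(G^L,\ J,\ F,\ \psi^\flat:G^LJ\to F,\ \phi^\flat:F\to JG^L).$$
Compatibility of mates with composition gives homotopies
$$p_0r\simeq sp_1,\qquad p_1r\simeq p_2,\qquad p_2r\simeq sp_0.\tag{3}$$
In each case both sides have the same pair of functors, and the homotopy moves only the transformation between their composites.

**Lemma 5.4.** *There is a homotopy $\tau:\lambda p_0\simeq\lambda p_1$. It is the trace of a homotopy between operators on $H(G)$, and the latter is natural for functors intertwining the data $(F,G,J,\phi,\psi)$.*

*Proof.* Put $H'(G)=\int^{x,x'}[x,Gx']\otimes[x',x]$. The two co-Yoneda equivalences $H'(G)\to H(G)$,
$$c_1(\xi,\zeta)=(x,G\zeta\circ\xi),\qquad c_2(\xi,\zeta)=(x',\xi\zeta),$$
are naturally homotopic by the defining relation of the coend. Define an operator on $H'(G)$ by
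$$q(\xi,\zeta)=\big(\psi_x\circ J\zeta:Jx'\to GFx,\ \ \phi_{x'}\circ F\xi:Fx\to Jx'\big).$$
Naturality of $\phi$ gives $c_2q\simeq\rho(p_0)c_1$, and naturality of $\psi$ gives $c_1q\simeq\rho(p_1)c_2$. Hence $\rho(p_0)\simeq\rho(p_1)$.

These are maps and homotopies of bimodules, linear in $\phi$ and $\psi$, so their traces pass to $\mathcal K$. They use only composition, so they commute with intertwining functors. ∎

## 6. Proof of Theorem D

Suppose that $\mathcal C$ is based and $\det\mathcal C=-1$.

### Step 1. Normalization

Put $X=\bigoplus X_i$ and form the one-point extension of $\mathcal C$. Its objects are triples $(y,x,\,y\otimes X\to x)$ with $y\in\operatorname{Perf}k$ and $x\in\mathcal C$. The new object $e=(k,X,\mathrm{id})$ satisfies
$$[e,e]=k,\qquad[e,x]=0,\qquad[x,e]=[x,X]\qquad(x\in\mathcal C).$$
Adding $e$ to the $X_i$ gives a based category with the same determinant. After repeating this, we may assume that $n\geq4$ is even and that the following holds.

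$(*)$ There are an object $e$ with $[e,e]=k$ and maps $X_i\to e$ for which every $[X_i,X_i]\to[X_i,e]$ is split injective.

Applied to $(\operatorname{Perf}k)^{n-1}$, the same construction gives a based category $\mathcal C'$ of rank $n$ that satisfies $(*)$ and has determinant $+1$.

Let $\mathcal S=(\operatorname{Perf}k)^n$. The chosen objects define functors $\iota:\mathcal S\to\mathcal C$ and $\iota':\mathcal S\to\mathcal C'$, both isomorphisms on $HH_*$.

### Step 2. Spreading a category over the torus

Take $R=\mathbb T\otimes k$ and $\Delta=\Delta_m$ as in Proposition 4.1, and put $\Pi=\pi_1R^{h\Delta}$.

Each $y\in\mathbb T$ gives a map $k\to R$, and hence a base change $\mathcal C_y$. The tensor products
$$\bigotimes_{\delta\in\Delta}\mathcal C_{y+\delta}$$
over $R$ form a local system on $\mathbb T/\Delta$. Let $N\mathcal C$ be its value at $0$, a smooth proper $R$-linear category. The group $\Delta$ acts on the pair $(R,N\mathcal C)$. Monodromy gives a commuting $R$-linear action $v\mapsto g_v$ of $\pi_1(\mathbb T/\Delta)=\mathbb Z^2$.

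The construction $N$ also applies to functors, transformations and $k$-modules. We apply Section 5 to $N\mathcal C$, $N\mathcal C'$ and $N\mathcal S$. **From now on all points, paths and maps are $\Delta$-equivariant.**

For a positively oriented basis $(u,v)$ of $\mathbb Z^2$, the action gives points
$$\alpha(u,v)=(g_u,g_v,\mathrm{can})\in\mathcal H,\qquad\omega(u,v)=(g_u,g_v,g_{u+v},\mathrm{can},\mathrm{can})\in\mathcal K.$$
Since $g_v^L=g_{-v}$, we have $s\alpha(u,v)=\alpha(-v,u)$ and $r\omega(u,v)=\omega(-v,u+v)$. Put
$$Z_{\mathcal C}(u,v)=\lambda\alpha(u,v)=\operatorname{tr}\big(g_u\mid H(g_v)\big)\in\Omega^\infty R^{h\Delta}.$$
A $k$-linear functor that induces an equivalence on $H(g_v)$ gives a path between the corresponding traces.

**Lemma 6.1.**

1. *The functors $\iota$ and $\iota'$ induce equivalences on $H(g_v)$.*
2. *The class of $Z_{\mathcal S}(u,v)$ in $\pi_0R^{h\Delta}$ is $n$.*
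3. *Let $V:\mathcal S\to\mathcal S$ act on $K_0$ by $[V]\in GL_n(\mathbb Z)$. Then $V$ induces a loop at $Z_{\mathcal S}(u,v)$, whose class is $0$ if $\det[V]=1$ and $\eta$ if $\det[V]=-1$.*

*Proof.* The basis splits $\mathbb T$ as a product of two circles. Accordingly $N=N_uN_v$, where each factor is the analogous construction for a circle and its subgroup $\mathbb Z/m$.

The Hochschild homology over $\mathbb S$ of $\mathcal C^{\otimes m}$, twisted by cyclic permutation, is the $m$-fold edgewise subdivision of $THH(\mathcal C)$. The same holds for $k$. By base change, the module $H(g_v)$ for $N_v\mathcal C$ is $THH(\mathcal C)$, with its $THH(k)$-module structure and $\mathbb Z/m$-action. By Künneth, for $N\mathcal C$ we get
$$(H(g_v),g_u)\simeq(N_uTHH(\mathcal C),\ \text{monodromy}),\tag{4}$$
naturally in $\mathcal C$.

The $THH(k)$-module $THH(\mathcal C)$ is perfect, being of the form $H(g_v)$. Its base change to $k$ is $HH(\mathcal C)$. So (1) follows from Nakayama's lemma.

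We have $THH(\mathcal S)=THH(k)[I]$ with $I=\{1,\dots,n\}$. For $\mathcal S$, the pair (4) is therefore $R[I^m]$ with the cyclic shift. The trace of a permutation is naturally its fixed set, as one computes in the symmetric monoidal category of spans of finite sets. Here the fixed set is $I$, with trivial $\Delta$-action. So $Z_{\mathcal S}(u,v)$ is, naturally in $I$, the image of $I$ under
$$\mathrm{Fin}^{\simeq}\to\Omega^\infty\mathbb S\to\Omega^\infty R^{h\Delta}.$$
This proves (2), and shows that a transposition induces $\eta$.

By additivity of $THH$ with its circle action, $V$ acts equivariantly on $THH(k)^n$ by the integer matrix $[V]$. By (4), the loops in (3) thus define a homomorphism $GL_n(\mathbb Z)\to\Pi$. It factors through the determinant, because $\Pi$ is abelian and $n\geq3$. ∎

### Step 3. Negligible loops

**Lemma 6.2.** *For $N\mathcal C$ and $N\mathcal C'$, the following loops have class in $2\Pi$:*

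- *the value at $\alpha(u,v)$ of any loop of functionals $\mathcal H\to R$;*
- *the image under $\lambda$ of any loop at $\alpha(u,v)$ that moves only the transformation $g_ug_v\to g_vg_u$.*

*Proof.* Both classes have the form $\operatorname{tr}(zg_u\mid H(g_v))$ with $z\in\pi_1[\mathrm{id},\mathrm{id}]^{h\Delta}$. For the first this is Lemma 5.1. For the second, use $[g_ug_v,g_vg_u]\simeq[\mathrm{id},\mathrm{id}]$.

Let $\epsilon:\mathcal S\to\operatorname{Perf}k\to\mathcal C$ send every generator to $e$. Condition $(*)$ gives a transformation $\iota\to\epsilon$ with $[\iota,\iota]\to[\iota,\epsilon]$ split injective. Applying $N$ shows that $[N\iota,N\iota]\to[N\iota,N\epsilon]$ is equivariantly split injective.

Since $[Ne,Ne]=R$, the element $z$ acts on $N\epsilon$ by a scalar $z_0\in\Pi$. Naturality of $z$ and the split injection show that it acts on $N\iota$ by $z_0$ as well. By Lemma 6.1(1), it acts on $H(g_v)$ by $z_0$. By Lemma 6.1(2) the trace is $nz_0$, and $n$ is even. ∎

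### Step 4. Two relations

For every basis, Lemma 6.1 gives a *comparison path*
$$Z_{\mathcal C}(u,v)\simeq Z_{\mathcal S}(u,v)\simeq Z_{\mathcal C'}(u,v).$$
For each of our categories, Section 5 gives paths
$$\begin{aligned}\sigma&:Z(u,v)\to Z(-v,u),\\ \tau&:Z(u,v)\to Z(u+v,v),\\ \theta&:Z(u,v)\to Z(-u,-v).\end{aligned}$$
Such a path for $\mathcal C$, its counterpart for $\mathcal C'$, and the comparison paths at their ends form a loop. Call its class in $\Pi$ the *defect* of the path. Defects add under concatenation.

*The defect of $\tau$ is $0$.* This is the naturality in Lemma 5.4, applied to the $\mathbb Z^2$-equivariant functors $N\iota$ and $N\iota'$.

*The defect of $\theta$ is $\eta$.* At $\alpha(u,v)$, the pairing (2) and the transposition homotopy of Lemma 5.3 are constructed solely from the $\mathbb Z^2$-equivariant bifunctor $[-,-]$. Pulling this bifunctor back along $N\iota$ gives $[-,NV-]$, where $V=\iota^R\iota$ and $\iota^R$ is the right adjoint.

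Hence $\theta_{\mathcal C}$, transported to $\mathcal S$, is the loop induced by $V$ followed by $\theta_{\mathcal S}$. The matrix $[V]$ is the Euler matrix of $\mathcal C$. The same description holds for $\mathcal C'$. The two determinants are $-1$ and $+1$, so Lemma 6.1(3) gives the claim.

Let $x(u,v)$ be the defect of $\sigma$ at $(u,v)$. Everything above is natural under automorphisms of the group $\mathbb T$, so
$$x(hu,hv)=h\cdot x(u,v)\qquad(h\in SL_2(\mathbb Z)).\tag{5}$$

The homotopies $\sigma$, $\sigma s$ and $\theta^{-1}$ form a loop $\lambda\simeq\lambda s\simeq\lambda s^2\simeq\lambda$ of functionals on $\mathcal H$. Evaluate it at $\alpha(u,v)$ for both $\mathcal C$ and $\mathcal C'$. Lemma 6.2 gives
$$x(u,v)+x(-v,u)\equiv\eta\pmod{2\Pi}.\tag{6}$$

Using (3), we also have a loop of functionals on $\mathcal K\simeq\mathcal H$:
$$\lambda p_0\overset{\tau}{\simeq}\lambda p_1\overset{\sigma}{\simeq}\lambda sp_1\overset{\tau r}{\simeq}\lambda p_2\overset{\sigma}{\simeq}\lambda sp_2\overset{\tau r^2}{\simeq}\lambda sp_0\overset{\sigma^{-1}}{\simeq}\lambda p_0 .$$
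Evaluate it at $\omega(u,v)$. The homotopies (3) move only transformations, so by the second part of Lemma 6.2 they may be replaced, modulo $2\Pi$, by the canonical identifications. The resulting loop is
$$\begin{aligned}Z(u,v)&\xrightarrow{\tau}Z(u+v,v)\xrightarrow{\sigma}Z(-v,u+v)\xrightarrow{\tau}Z(u,u+v)\\&\xrightarrow{\sigma}Z(-u-v,u)\xrightarrow{\tau}Z(-v,u)\xrightarrow{\sigma^{-1}}Z(u,v).\end{aligned}$$
By the first part of Lemma 6.2, its class lies in $2\Pi$ for both categories. Taking defects gives
$$x(u,v)\equiv x(u+v,v)+x(u,u+v)\pmod{2\Pi}.\tag{7}$$

### Step 5. The contradiction

Take $(u,v)$ to be the standard basis. Let $x$ be the image of $x(u,v)$ in the module $M$ of Proposition 4.1. By (5), (6) and (7),
$$(1+h_0)x=\eta,\qquad x=(h_1+h_2)x,$$
where
$$h_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad h_1=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad h_2=\begin{pmatrix}1&1\\0&1\end{pmatrix}$$
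are the three involutions of $SL_2(\mathbb F_2)\cong S_3$.

Let $a\in\mathbb F_2[S_3]$ be the sum of the three even permutations. It is central and $ah_1=ah_2$, so the second equation gives $ax=0$. Since $\eta$ is invariant, the first equation gives
$$\eta=a\eta=(1+h_0)ax=0 .$$
This contradicts Proposition 4.1 and proves Theorem D. ∎

## References

- [AALP] G. Abrams, P. N. Ánh, A. Louly, E. Pardo, The classification question for Leavitt path algebras, *J. Algebra* 320 (2008).
- [ALPS] G. Abrams, A. Louly, E. Pardo, C. Smith, Flow invariants in the classification of Leavitt path algebras, *J. Algebra* 333 (2011).
- [AB] P. Ara, M. Brustenga, Module theory over Leavitt path algebras and K-theory, *J. Pure Appl. Algebra* 214 (2010).
- [AF] D. Ayala, J. Francis, Factorization homology of topological manifolds, *J. Topol.* 8 (2015).
- [AFH] D. Ayala, J. Francis, A. Howard, Natural symmetries of secondary Hochschild homology, arXiv:2111.08798.
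- [BN] D. Ben-Zvi, D. Nadler, Secondary traces, arXiv:1305.7177.
- [BD] B. Bilich, A. Dor-On, Graded classification of Leavitt path algebras in terms of strong shift equivalence, arXiv:2609.11834.
- [BF] W. Burgess, K. Fuller, On quasihereditary rings, *Proc. Amer. Math. Soc.* 106 (1989).
- [CH] G. Cortiñas, R. Hazrat, Classification conjectures for Leavitt path algebras, arXiv:2401.04262.
- [CM] G. Cortiñas, D. Montero, Homotopy classification of Leavitt path algebras, *Adv. Math.* 362 (2020).
- [DR] V. Dlab, C. M. Ringel, Every semiprimary ring is the endomorphism ring of a projective module over a quasi-hereditary ring, *Proc. Amer. Math. Soc.* 107 (1989).
- [Ei] S. Eilenberg, Algebras of cohomologically finite dimension, *Comment. Math. Helv.* 28 (1954).
- [En] H. Enomoto, The Cartan determinant conjecture for representation-finite algebras, arXiv:2608.23132.
- [JS] R. Johansen, A. Sørensen, The Cuntz splice does not preserve ∗-isomorphism of Leavitt path algebras over ℤ, *J. Pure Appl. Algebra* 220 (2016).
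- [Ke] B. Keller, Invariance and localization for cyclic homology of DG algebras, *J. Pure Appl. Algebra* 123 (1998).
- [KN] A. Krause, T. Nikolaus, Bökstedt periodicity and quotients of DVRs, *Compos. Math.* 158 (2022).
- [LS] V. Lunts, O. Schnürer, Smoothness of equivariant derived categories, *Proc. London Math. Soc.* 108 (2014).
- [Pr] R. Preusser, Leavitt path algebras of hypergraphs, arXiv preprint (2019).
- [Qu] D. Quillen, The spectrum of an equivariant cohomology ring I, *Ann. of Math.* 94 (1971).
- [Rø] M. Rørdam, Classification of Cuntz–Krieger algebras, *K-Theory* 9 (1995).
- [Ve] T. Veen, Detecting periodic elements in higher topological Hochschild homology, *Geom. Topol.* 22 (2018).
- [Wi] G. Wilson, The Cartan map on categories of graded modules, *J. Algebra* 85 (1983).
- [Za] D. Zacharia, On the Cartan matrix of an Artin algebra of global dimension two, *J. Algebra* 82 (1983).
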